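\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\poly}{poly}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\wt}{\widetilde}

\title{The Limits of Adaptive Row Sampling:\\ Pass Complexity of Quantile Regression and Linear Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that adaptive row sampling, like every streaming algorithm with small memory, needs a number of passes polynomial in the dimension $d$ to solve quantile regression to high accuracy. For quantile parameter $\tau$ and accuracy $\eps$, there is a threshold at memory $1/(\tau\eps)$, up to $\poly(d)$ and logarithmic factors. Above it logarithmically many passes suffice, and below it $\wt\Omega(d^{1/3})$ passes are necessary. We also determine the pass complexity of two closely related problems. Solving a linear program with $n$ constraints in $s$ bits of memory takes $\Theta(d\log n/\log s)$ passes, so Clarkson's algorithm is optimal. The previous lower bound did not grow with $d$. For $\ell_\infty$ regression, the best approximation factor achievable with $T$ passes and polynomial memory is $\wt\Theta(1+\sqrt{d/T^3})$. All our lower bounds are unconditional.
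\end{abstract}

\section{Introduction}
In overconstrained regression one is given $A\in\RR^{n\times d}$ and $b\in\RR^n$ with $n\gg d$, and one seeks $x\in\RR^d$ that minimizes a loss of $Ax-b$. Row sampling replaces the input by a few reweighted rows, and is a standard way to solve such problems quickly and in little memory. For quantile regression the loss is $\rho_\tau(y)=\sum_i\rho_\tau(y_i)$, where $\tau\in(0,1]$ and
\[
\rho_\tau(t)=\begin{cases}t& t\ge0,\\ -\tau t& t<0.\end{cases}
\]
Improving on the cubic bound of Yang et al.~\cite{YMM}, Li, Wang, Yang and Zhang~\cite{LWYZ} showed that $\wt O(d/(\eps^2\tau^2))$ rows,\footnote{The notations $\wt O$, $\wt\Omega$ and $\wt\Theta$ hide factors polylogarithmic in $n$, $d$, $1/\eps$ and $1/\tau$.} drawn according to $\ell_1$ Lewis weights~\cite{CP}, preserve this loss up to a factor of $1\pm\eps$. They asked for lower bounds, and more broadly where the limits of row sampling lie. For a single sample and $\tau=1$ the answer is now essentially known. Reis and Rothvoss~\cite{RR} proved that $O(d/\eps^2)$ rows suffice, and Li~\cite{Li} proved that no linear embedding does better by more than logarithmic factors.

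An algorithm, however, need not stop after one sample. It can solve the reduced problem, inspect the residuals and sample again. For $\ell_p$ regression with any fixed $1<p\le2$, this reaches accuracy $\eps$ in polylogarithmically many rounds of $\wt O(d)$ rows each~\cite{JLLS}. Nothing of the kind is known for the quantile loss, even when $\tau=1$. Such an algorithm would be of great interest, because quantile regression with small $\tau$ or small $\eps$ is as general as linear programming.

The natural model for this question is multi-pass streaming, which covers all sampling rules and all other ways of summarizing the rows. Chan and Chen~\cite{CC} studied linear programming in this model. Assadi, Karpov and Zhang~\cite{AKZ} adapted Clarkson's adaptive sampling algorithm~\cite{Clarkson} to run in $O(dr)$ passes with $n^{1/r}\poly(d\log n)$ bits of memory. The interior point method of Lee and Sidford~\cite{LS} gives $\wt O(\sqrt d\log(1/\eps))$ passes with $\wt O(d^2)$ words~\cite{LSZZZ}. The known lower bounds are far weaker. For memory $s$, they give $\Omega(\log n/\log s)$ passes in dimension two or three~\cite{GM,AKZ}. Polynomial pass bounds are known for related problems such as weighted minimum $s$-$t$ cut, but only against subquadratic memory~\cite{ACK}. To our knowledge, nothing excluded an algorithm that solves every linear program in $O(\log n)$ passes with $\poly(d\log n)$ memory. Is a polynomial number of passes really needed? We show that it is.

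\paragraph{Our Contributions.}
Our first result concerns quantile regression. Constants $c$ and $C$ are absolute and positive.

\begin{theorem}\label{thm:lower}
Let $\tau\in(0,1]$ and $\eps>0$ with $\tau\eps\le1/32$, and put $L=\ln\frac1{\tau\eps}$. Suppose that a $T$-pass algorithm with $s$ bits of memory finds a $(1+\eps)$-approximate minimizer of $\rho_\tau(Ax-b)$ whenever $A$ has $d$ columns and all entries are integers of magnitude $O(d)$.
\begin{enumerate}[label=(\roman*)]
\item If $T\le c(d/L)^{1/3}$, then $\displaystyle s\ge\frac{c\,d}{\tau\eps\,T^6L}$.
\item If $\ln(sd)\le cL$, then $\displaystyle T\ge c\min\left\{\Big(\frac{dL^2}{\ln(sd)}\Big)^{1/3},\ \frac d{\ln(sd)}\right\}$.
\end{enumerate}
\end{theorem}

For example, take $\tau=1$ and let $s$ be any fixed polynomial in $d$. Then some accuracy $\eps=1/\poly(d)$ requires $\Omega((d\log d)^{1/3})$ passes, and accuracy $2^{-d}$ requires $\Omega(d/\log d)$ passes. Hence the high-accuracy sampling algorithms for $1<p\le2$ have no analogue at $p=1$. Part (i) shows that polylogarithmically many passes require memory $\wt\Omega(d/(\tau\eps))$. Its dependence on $\tau$ and $\eps$ is attained by a single Lewis weight sample, combined with one gradient computation per pass.

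\begin{theorem}\label{thm:upper}
For $\tau,\eps\in(0,1]$, there is an algorithm that finds a $(1+\eps)$-approximate minimizer of $\rho_\tau(Ax-b)$ in $O(\log\frac{2n}{\tau\eps})$ passes. It stores $O(\frac{d^2}{\tau\eps}\log\frac{2d}{\tau\eps})$ rows and $O(d^2)$ further real numbers.
\end{theorem}

Thus adaptivity lowers the factor $1/\eps^2$ to $1/\eps$. On the other hand, by Theorem~\ref{thm:lower}(i), memory below $1/(d\tau\eps)$ forces $\Omega((d/L)^{1/3})$ passes. Next we treat two relatives of extreme quantile regression, for which we obtain matching bounds on the number of passes.

\paragraph{Chebyshev Regression.}
For the problem $\min_x\|Ax-b\|_\infty$, Woodruff and Yasuda~\cite{WY} achieve approximation factor $O(\sqrt{d\log n})$ in one pass. Jambulapati, Liu and Sidford~\cite{JLS} achieve a constant factor with $\wt O(d^{1/3})$ linear system solves. We determine the whole tradeoff, and in particular show that the exponent $1/3$ is optimal.

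\begin{theorem}\label{thm:cheb}
\begin{enumerate}[label=(\roman*)]
\item If a $T$-pass algorithm with $s$ bits of memory finds an $\alpha$-approximate minimizer of $\|Ax-b\|_\infty$, then $\alpha^2T^3\ge cd/\ln(sT)$. This holds already for $O(sT^4)$ rows with entries in $\{-1,0,1\}$.
\item For $T\le d\le n$ and integer entries of magnitude $\poly(n)$, there is a $T$-pass algorithm with $\poly(d\log n)$ bits of memory and approximation factor $O\big(1+\sqrt{d\log^3n/T^3}\big)$.
\end{enumerate}
\end{theorem}

\paragraph{Linear Programming.}
Finally, we close the gap of a factor $d$ between the upper and lower bounds of~\cite{AKZ}.

\begin{theorem}\label{thm:lp}
Let $d\ge7$, $s\ge d\log_2n$ and $n\ge s^C$. Every algorithm with $s$ bits of memory that finds an optimal solution of a linear program with $d$ variables and $n$ constraints makes $\Omega(d\log n/\log s)$ passes. This holds even if all coefficients are integers of magnitude at most $n$ and each constraint involves at most six variables.
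\end{theorem}

Taking $r=\Theta(\log n/\log s)$ in~\cite{AKZ} matches this bound up to a constant factor, as soon as $s$ exceeds a fixed polynomial in $d\log n$.

All the lower bounds hold for two communicating players who each own some of the rows, so they also bound the number of rounds of distributed algorithms. We do not determine the number of passes for general quantile regression or linear programming at accuracy $1/\poly(d)$. Its exponent is now known to lie between $1/3$ and $1/2$.

Our proofs are reductions from pointer chasing~\cite{NW}. The difficulty is that a convex program has fractional solutions. A relaxation of one pointer step typically amplifies errors by a constant factor or more, which allows only $O(\log(1/\eps))$ steps. We encode pointers by nearly orthogonal vectors, so that the errors of the steps merely add up. The resulting exponent $1/3$ comes from a calculation similar to Nemirovski's lower bound for parallel convex optimization~\cite{Nem}. That bound hides constraints behind an oracle, whereas here the algorithm reads every row in every pass.

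\paragraph{Organization.}
Section~\ref{sec:pre} describes the model and the tools. Section~\ref{sec:lower} gives the constructions behind Theorem~\ref{thm:lower}, and Section~\ref{sec:upper} gives the algorithm of Theorem~\ref{thm:upper}. Sections~\ref{sec:cheb} and~\ref{sec:lp} treat Chebyshev regression and linear programming. Section~\ref{sec:conclusion} lists open problems. Complete proofs appear in the appendix.

\section{Preliminaries}\label{sec:pre}

\paragraph{Notations.}
We write $[n]=\{1,\dots,n\}$ and $t_+=\max\{t,0\}$. The $i$-th row of $A$, as a column vector, is $A_i$. We identify a row of $[A\ b]$ with the affine function $x\mapsto\langle A_i,x\rangle-b_i$.

\paragraph{Streaming Algorithms.}
A $T$-pass algorithm with $s\ge2$ bits of memory reads the rows $T$ times, in a fixed worst-case order, and keeps $s$ bits between consecutive rows. Its computation is unrestricted and its random bits are free. Its output is determined by its final state and its random bits, and must be correct with probability at least $2/3$. A pass suffices to draw a sample whose probabilities depend on each row and on everything stored so far, so adaptive row sampling is a special case. Only in Theorem~\ref{thm:upper} do we count exact real numbers rather than bits.

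\paragraph{Pointer Chasing.}
Fix a set of $m$ \emph{keys}, with $m$ even, a key $u_0$, and a set $U$ of $m/2$ keys. Let $\pi_1,\dots,\pi_k$ be permutations of the keys, and put $u_j=\pi_j(u_{j-1})$. Alice holds the permutations of odd index and Bob those of even index. They must decide whether $u_k\in U$. The following is a version for permutations of the bound of Nisan and Wigderson~\cite{NW}. We include a proof for completeness.

\begin{lemma}\label{lem:pointer}
Suppose the players alternately send $k-1$ messages of $s$ bits each, Bob first, and on every input the last message gives the right answer with probability at least $2/3$. Then $s\ge m/(36k^3)$.
\end{lemma}

We encode keys by random sign vectors. Hoeffding's inequality and a union bound give the following.

\begin{lemma}\label{lem:code}
For $Q\ge2$, $\delta\in(0,1)$ and $\kappa=\lceil4\delta^{-2}\ln Q\rceil$, there are $v_1,\dots,v_Q\in\{-1,1\}^\kappa$ with $|\langle v_e,v_{e'}\rangle|\le\delta\kappa$ for all $e\ne e'$.
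\end{lemma}

\paragraph{Lewis Weights.}
The iteration of Cohen and Peng~\cite{CP} updates $w_i\leftarrow(A_i^\top M^\dagger A_i)^{1/2}$, where $M=\sum_iA_iA_i^\top/w_i$. Each step takes one pass, and only $M$ has to be stored. A constant-factor overestimate of its fixed point has the two properties that we need.

\begin{lemma}[\cite{CP}]\label{lem:lewis}
In $O(\log n)$ passes, storing $O(d^2)$ numbers, one can compute a matrix from which a weight $w_i$ is obtained for any given row, such that $W=\sum_iw_i=O(d)$ and $|\langle A_i,x\rangle|\le w_i\|Ax\|_1$ for all $i$ and $x$.
\end{lemma}

\section{Lower Bounds Based on Pointer Chasing}\label{sec:lower}

We first isolate what makes an instance of quantile regression hard.

\begin{definition}\label{def:hard}
A \emph{hard system} with \emph{offset} $\Lambda$ and \emph{gap} $\Gamma$ assigns to each input $\pi_1,\dots,\pi_k$ a list of affine functions $\ell_1,\ell_2,\dots$, each of which one of the players can write down alone, such that
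\begin{enumerate}[label=(\alph*)]
\item $\sum_i\ell_i(x)=-\Lambda$ for all $x$;
\item if $u_k\notin U$, then some $x$ satisfies $\ell_i(x)\le0$ for all $i$;
\item if $u_k\in U$, then $\sum_i\ell_i(x)_+\ge\Gamma$ for all $x$.
\end{enumerate}
\end{definition}

Since $\rho_\tau(t)=(1+\tau)t_+-\tau t$, property (a) gives
\begin{equation}\label{eq:identity}
\sum_i\rho_\tau(\ell_i(x))=\tau\Lambda+(1+\tau)\sum_i\ell_i(x)_+ .
\end{equation}
So an approximate minimizer of the quantile loss distinguishes (b) from (c).

\begin{lemma}\label{lem:reduction}
Let $k=2T+3$. If there is a hard system in at most $d$ variables with $\tau\eps\Lambda<\Gamma/2$, then every $T$-pass algorithm for $(1+\eps)$-approximate quantile regression uses $s\ge m/(36k^3)$ bits.
\end{lemma}

Now we describe the encoding. Fix $B\ge1$, an even $Q\ge2$ and $\delta\in(0,1/2]$. A key is a pair $u=(a,e)\in[B]\times[Q]$, and we call $a$ its \emph{bucket}. Thus $m=BQ$. Let $U=\{(a,e):e\le Q/2\}$, and take $v_1,\dots,v_Q$ from Lemma~\ref{lem:code}.

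For each \emph{layer} $j\in[k]$ and each bucket $a$ there are variables $x_{j,a}\in\RR^\kappa$ and $\beta_{j,a}\in\RR$. We impose $\sum_a\beta_{j,a}=1$ by substituting for $\beta_{j,B}$. This leaves at most $kB(\kappa+1)$ variables. For a key $u=(a,e)$ put
\[
\chi_{j,u}=\langle v_e,x_{j,a}\rangle,\qquad \beta_{j,u}=\beta_{j,a}.
\]
Layer $0$ consists of constants: $\chi_{0,u_0}=1$, $\chi_{0,u}=0$ for $u\ne u_0$, and $\beta_{0,u}=0$ for all $u$.

The \emph{intended point} stores the key $u_j=(a,e)$ in layer $j$. It has $x_{j,a}=v_e/\kappa$ and $\beta_{j,a}=1$, and the other variables of the layer are zero. At this point, for $0\le j\le k$,
\begin{equation}\label{eq:intended}
\chi_{j,u_j}=1,\qquad |\chi_{j,u}|\le\delta\beta_{j,u}\le\delta\quad\text{for }u\ne u_j .
\end{equation}
Define \emph{residuals} and \emph{tolerances} by
\begin{align*}
R_{j,u}&=\chi_{j,\pi_j(u)}-\chi_{j-1,u},&\sigma_{j,u}&=\delta(\beta_{j,\pi_j(u)}+\beta_{j-1,u})&&(j\in[k],\ u\text{ any key}),\\
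R_{k+1,u}&=-\chi_{k,u},&\sigma_{k+1,u}&=\delta\beta_{k,u}&&(u\in U).
\end{align*}
Those of layer $j\le k$ depend only on $\pi_j$. They have two properties.

\begin{lemma}\label{lem:chain}
If $u_k\notin U$, then all the inequalities $|R_{j,u}|\le\sigma_{j,u}$ hold at the intended point. If $u_k\in U$, then $\sum_{j=1}^{k+1}R_{j,u_{j-1}}=-1$ at every point.
\end{lemma}

\begin{proof}
At the intended point $R_{j,u_{j-1}}=1-1=0$ for $j\le k$. If $u\ne u_{j-1}$, then $\pi_j(u)\ne u_j$ because $\pi_j$ is injective, so \eqref{eq:intended} bounds both terms of $R_{j,u}$. It also bounds $R_{k+1,u}$, since $u\in U$ differs from $u_k$. For the second claim, the sum telescopes to $-\chi_{0,u_0}$.
\end{proof}

The tolerances along the path add up to about $2k\delta$, so $\delta=\Theta(1/k)$ is small enough to keep a constant gap. Each of the $k$ layers then needs $O(k^2\ln Q)$ variables per bucket, which explains the exponent $1/3$. The buckets multiply the number of keys without increasing the offset.

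\begin{lemma}\label{lem:sys1}
Let $\delta=1/(4k)$. The functions $R_{j,u}-\sigma_{j,u}$ and $-R_{j,u}-\sigma_{j,u}$, together with the functions $-2\delta\beta_{j,a}$ for $j\in[k]$ and $a\in[B]$, form a hard system with $\Lambda\le2Q$ and $\Gamma=1/2$.
\end{lemma}

When the accuracy is very high, we can let errors grow slowly from layer to layer, and use fewer variables.

\begin{lemma}\label{lem:sys2}
Let $B=1$ and $\lambda=1+4\delta$. Consider the functions
\[
(1-\chi_{j,\pi_j(u)})-\lambda(1-\chi_{j-1,u})\quad(j\in[k],\ u\text{ any key}),\qquad \chi_{k,u}-\tfrac12\quad(u\in U),
\]
and for each such function $\ell$ also the function $-\ell-5$. They form a hard system with $\Lambda\le5(k+1)m$ and $\Gamma=\frac12e^{-4\delta k}$.
\end{lemma}

Theorem~\ref{thm:lower} follows by inserting these two systems into Lemma~\ref{lem:reduction}. The parameters are chosen in Section~\ref{app:lower}.

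\section{Solving Quantile Regression in Few Passes}\label{sec:upper}

Let $F(x)=\rho_\tau(Ax-b)$ and $\eps'=\eps/20$. For $\mu>0$ consider the smoothed loss
\[
\psi(t)=\max_{-\tau\le y\le1}\big(yt-\mu y^2/2\big).
\]
It is convex, differentiable and piecewise quadratic, with $|\psi'|\le1$ and $\rho_\tau-\mu/2\le\psi\le\rho_\tau$. Let $G_i(x)=\psi(\langle A_i,x\rangle-b_i)$ and $G=\sum_iG_i$. The Bregman divergence of $G_i$ is
\[
D_i(x,y)=G_i(x)-G_i(y)-\langle\nabla G_i(y),x-y\rangle,
\]
and we put $D=\sum_iD_i$. Algorithm~\ref{alg:quantile} computes the linear part of $G$ exactly and samples only $D$. This is the idea of statistical preconditioning~\cite{SSZ}, and our analysis follows that of the Bregman gradient method~\cite{LFN}. The point is that $D$ needs only a constant relative error.

\begin{algorithm}[ht]
\begin{algorithmic}[1]
\STATE Compute a least squares solution $x_0$ and $\zeta=\|Ax_0-b\|_2$. If $\zeta=0$, return $x_0$. Set $\mu=\eps'\tau\zeta/n$.
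\STATE Compute the weights of Lemma~\ref{lem:lewis}.
\STATE Draw $N=O(\frac{d^2}{\tau\eps}\log\frac{2d}{\tau\eps})$ independent rows $i_1,\dots,i_N$ with probabilities $w_i/W$. Let $\wt D=\frac{5W}{4N}\sum_{j=1}^ND_{i_j}/w_{i_j}$.
\STATE For $t=0,1,\dots,O(\log\frac{2n}{\tau\eps})$, compute $\nabla G(x_t)$ in one pass, and let $x_{t+1}$ minimize $\langle\nabla G(x_t),x\rangle+\wt D(x,x_t)$.
\STATE Return the last iterate.
\end{algorithmic}
\caption{Multi-pass algorithm for quantile regression}\label{alg:quantile}
\end{algorithm}

\begin{lemma}\label{lem:sample}
Let $\mathcal E(x,y)=\eps'(F(x)+F(y))$. With probability at least $0.9$, all $x,y\in\RR^d$ satisfy
\begin{equation}\label{eq:sandwich}
D(x,y)-\mathcal E(x,y)\le\wt D(x,y)\le\tfrac32D(x,y)+\mathcal E(x,y).
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:contract}
Suppose \eqref{eq:sandwich} holds. Let $x^*$ minimize $F$, and put $\Psi_t=F(x_t)-F(x^*)+\wt D(x^*,x_t)$. Then the iterates exist and $\Psi_{t+1}\le\frac12\Psi_t+6\eps'F(x^*)$.
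\end{lemma}

Theorem~\ref{thm:upper} follows from these two lemmas, as shown in Section~\ref{app:upper}.

\section{Chebyshev Regression}\label{sec:cheb}

The lower bound of Theorem~\ref{thm:cheb} uses the residuals $R_{j,u}$ with $B=1$ directly as rows. By Lemma~\ref{lem:chain}, the optimum is at most $2\delta$ if $u_k\notin U$, and at least $1/(k+1)$ otherwise.

\begin{remark}
Many iterative methods access the data only through weighted Gram matrices of $[A\ b]$, in which the weight of a row depends on that row and on the matrices formed earlier. Iteratively reweighted least squares is an example. If such a method works with $\poly(d)$ bits of precision, then $T\le d$ iterations form a $T$-pass algorithm with $\poly(d)$ memory. By Theorem~\ref{thm:cheb}(i), it needs $\Omega((d/\log d)^{1/3})$ iterations to reach a constant approximation factor, whatever its weights and step rules are.
\end{remark}

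The matching upper bound is Algorithm~\ref{alg:cheb}. It combines Clarkson's reweighting~\cite{Clarkson} with a form of the width reduction of Christiano et al.~\cite{CKMST}. Reweighting ensures that each row is violated by few iterates. Storing the worst row ensures that most iterates have no large violation.

\begin{algorithm}[ht]
\begin{algorithmic}[1]
\STATE Apply Lemma~\ref{lem:wy} to $[A\ b]$, obtaining a set $S$ of rows. Let $H(x)=\|A_Sx-b_S\|_2$ and $\theta_0=\min H$. If $\theta_0=0$ or $T\le3$, return a minimizer of $H$. Set $J=T-3$.
\FOR{every power of two $\theta\in[\theta_0/\sqrt{|S|},\,2\theta_0]$, in parallel}
\STATE Say that $x$ \emph{violates} row $i$ if $|\langle A_i,x\rangle-b_i|>\theta$. Let $\mathcal R=\emptyset$.
\FOR{$t=1,\dots,J+1$}
\STATE In one pass, give each row the weight $2^h$, where $h$ is the number of earlier iterates that violate it. Add to $\mathcal R$ a sample of $O(dJ\log(2J))$ rows drawn by weight. If $t>1$, also add a row with the largest absolute residual at $x_{t-1}$.
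\STATE Let $x_t$ minimize $H$ among the points that violate no row of $\mathcal R$. If there is none, discard $\theta$.
\ENDFOR
\STATE Let $x_\theta$ be the average of the $\lceil J/2\rceil$ points among $x_1,\dots,x_J$ with the smallest $\|Ax_t-b\|_\infty$.
\ENDFOR
\STATE In a final pass, select and return the best $x_\theta$.
\end{algorithmic}
\caption{$T$-pass algorithm for Chebyshev regression}\label{alg:cheb}
\end{algorithm}

\section{Exact Linear Programming}\label{sec:lp}

For Theorem~\ref{thm:lp} we simulate $r=\Theta(\log n/\log s)$ pointer steps with a constant number of variables, and chain $\Theta(d)$ such blocks. Writing a pointer path in the digits of one number is familiar from lower bounds for the median~\cite{CCM}. What we add is a way to feed the last digit of one block into the next block while keeping the program convex.

In this section the keys are $0,\dots,m-1$, and $M=8m$.

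\begin{lemma}\label{lem:gadget}
Let $0\le q\le r$, where $r\ge1$, and let $h_1,\dots,h_q$ be permutations of the keys, each held by one of the players. For a key $u$ put $t^*(u)=\sum_{j=1}^qM^{q-j}(h_j\circ\dots\circ h_1)(u)$. Alice and Bob can construct, without communication, functions $F^A$ and $F^B$ of $(z,t)\in\RR^2$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Each is a maximum of at most $2m^{r+1}$ affine functions with integer coefficients of magnitude $M^{O(r)}$.
\item Each is $2Km$-Lipschitz in $z$, where $K=18M^{2r}$.
\item For every key $u$ and every $t\in\RR$,
\[
(F^A+F^B)(u,t)\ge(F^A+F^B)(u,t^*(u))+2|t-t^*(u)|.
\]
\end{enumerate}
\end{lemma}

We use the lemma twice per block, with $q=r$ and with $q=r-1$. If $t$ and $t'$ are the two minimizers, then $t-Mt'$ is the last key of the block. This is a linear function of the variables, so it can serve as the argument $z$ of the next block. Geometrically decreasing weights prevent later blocks from disturbing earlier ones. Section~\ref{app:lp} gives the details.

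\section{Conclusion}\label{sec:conclusion}
We have shown that below memory roughly $1/(\tau\eps)$, no form of adaptive row sampling solves quantile regression in fewer than $\wt\Omega(d^{1/3})$ rounds. For exact linear programming and for Chebyshev regression we have determined the number of passes, up to constant and logarithmic factors respectively.

Two gaps remain. Can quantile regression, or linear programming, be solved to accuracy $1/\poly(d)$ in $\wt O(d^{1/3})$ passes with memory a fixed polynomial in $d$? The best bound we know is $\wt O(\sqrt d)$. Also, Theorems~\ref{thm:lower}(i) and~\ref{thm:upper} agree in $\tau$ and $\eps$ but not in $d$. Do $\wt O(d/(\tau\eps))$ rows suffice with polylogarithmically many passes?

\appendix
\section{Additional Background}

\subsection{Random Permutations}
\begin{lemma}[\cite{CLL}]\label{lem:cll}
If $\pi$ is a uniformly random permutation of $[m]$ and $f_1,\dots,f_m:[m]\to[0,\infty)$, then
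\[
\E\prod_{u}f_u(\pi(u))\le\prod_u\Big(\frac1m\sum_vf_u(v)^2\Big)^{1/2}.
\]
\end{lemma}
Let $P$ be any distribution on permutations, and let $P_u$ be the law of $\pi(u)$ under $P$. Take $f_u=\sqrt{mP_u}$, so that the right-hand side equals $1$. The Gibbs variational inequality bounds $\E_P\ln\prod_uf_u(\pi(u))$ by $\mathrm{KL}(P\,\|\,\mathrm{uniform})$. That is,
\begin{equation}\label{eq:subadd}
\sum_u\mathrm{KL}(P_u\,\|\,\mathrm{uniform})\le2\,\mathrm{KL}(P\,\|\,\mathrm{uniform}).
\end{equation}

\subsection{Sampling and Coresets}
\begin{lemma}[\cite{LLS}]\label{lem:lls}
Let $\mathcal H$ be a class of $[0,1]$-valued functions with pseudo-dimension $\Delta$ on a finite probability space, and let $\nu,\xi\in(0,1/2]$. Let $\widehat\E$ be the empirical mean over at least $C\nu^{-1}(\Delta\log\frac1\nu+\log\frac1\xi)$ independent samples. With probability at least $1-\xi$, every $f\in\mathcal H$ satisfies $|\widehat\E f-\E f|\le\frac15\E f+\frac1{10}\nu$.
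\end{lemma}
The pseudo-dimension is $O(d)$ if the class has $O(d)$ real parameters and each test $f(i)>\theta$ is a Boolean combination of $O(1)$ polynomial inequalities of bounded degree in these parameters~\cite{GJ}.

\begin{lemma}[\cite{WY}]\label{lem:wy}
Let $X$ be an $n\times d$ matrix with integer entries of magnitude $\poly(n)$. One deterministic pass with $\poly(d\log n)$ bits finds a set $S$ of $O(d\log n)$ rows such that $\|Xz\|_\infty\le\|X_Sz\|_2$ for all $z$.
\end{lemma}

\section{Missing Proofs}

\subsection{Proof of Lemma~\ref{lem:pointer}}
\begin{proof}
Let the permutations be independent and uniform. By averaging, we may fix the random bits of the protocol. Note that message $t$ is sent by the holder of $\pi_{t+1}$.

Let $\mathcal F_t$ consist of the first $t$ messages and $\pi_1,\dots,\pi_t$. Let $\mathcal G_t$ consist of $\mathcal F_{t-1}$ and message $t$. Fixing the value of either one restricts the pair of inputs to a rectangle, so the two inputs remain independent. Let $\eta_t$ be the expected total variation distance between the law of $u_{t+1}$ given $\mathcal F_t$ and the uniform law. Then $\eta_0=0$.

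Fix $1\le t<k$. For a key $u$, let $\Delta(u)\in[0,1]$ be the distance from uniform of the law of $\pi_{t+1}(u)$ given $\mathcal G_t$. We have $\mathcal F_t=(\mathcal G_t,\pi_t)$, and $\pi_t$ is independent of $\pi_{t+1}$ given $\mathcal G_t$. Since $\mathcal F_t$ determines $u_t$, it follows that $\eta_t=\E\Delta(u_t)$. Moreover, message $t$ is independent of $\pi_t$ given $\mathcal F_{t-1}$. So $u_t$ has the same law given $\mathcal G_t$ as given $\mathcal F_{t-1}$. Therefore
\[
\eta_t\le\eta_{t-1}+\E\frac1m\sum_u\Delta(u)\le\eta_{t-1}+\sqrt{I(\pi_{t+1};\mathcal G_t)/m},
\]
where the second step uses Pinsker's inequality, Jensen's inequality and \eqref{eq:subadd}.

The permutations contained in $\mathcal G_t$ are independent of $\pi_{t+1}$, and the rest of $\mathcal G_t$ has $ts$ bits. Hence $I(\pi_{t+1};\mathcal G_t)\le ks$, and $\eta_{k-1}\le\sqrt{k^3s/m}$. The answer is determined by $\mathcal F_{k-1}$, so it is right with probability at most $\frac12+\eta_{k-1}$. Thus $\sqrt{k^3s/m}\ge1/6$.
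\end{proof}

\subsection{Proof of Lemma~\ref{lem:reduction}}
\begin{proof}
Assign each row to a player who can write it down, and put Bob's rows first in the stream. The players simulate the algorithm by exchanging its state, using shared random bits. After $2T$ messages both know the output $x$. Let $V_A$ and $V_B$ be the sums of $\ell_i(x)_+$ over the rows of Alice and of Bob.

Suppose the output is correct. If $u_k\notin U$, then the optimum is $\tau\Lambda$ by \eqref{eq:identity}, so $V_A+V_B\le\eps\tau\Lambda<\Gamma/2$. If $u_k\in U$, then $\max\{V_A,V_B\}\ge\Gamma/2$. So Bob reports whether $V_B\ge\Gamma/2$, and Alice announces the answer. This takes $2T+2=k-1$ messages, and Lemma~\ref{lem:pointer} applies.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:sys1}}
\begin{proof}
For $j\ge1$ we have $\sum_u\beta_{j,u}=Q$ and $\sum_{u\in U}\beta_{j,u}=Q/2$. Since each $\pi_j$ is a bijection, the tolerances sum to $\delta Q(2k-\frac12)\le Q/2$. The functions $-2\delta\beta_{j,a}$ sum to $-\frac12$. This gives (a) with $\Lambda\le Q+\frac12$. Property (b) follows from Lemma~\ref{lem:chain}, as all $\beta_{j,a}$ are nonnegative at the intended point.

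For (c), let $u_k\in U$ and fix any point. Let $V_1$ be the sum of the positive parts of the functions $\pm R_{j,u}-\sigma_{j,u}$, and let $V_2=\sum_{j,a}(-2\delta\beta_{j,a})_+$. By Lemma~\ref{lem:chain},
\[
1\le\sum_{j=1}^{k+1}|R_{j,u_{j-1}}|\le V_1+\sum_{j=1}^{k+1}\sigma_{j,u_{j-1}}=V_1+2\delta\sum_{j=1}^k\beta_{j,u_j}.
\]
Since $\sum_a\beta_{j,a}=1$, we have $\beta_{j,u_j}\le1+\sum_a(-\beta_{j,a})_+$. Hence $1\le V_1+V_2+2\delta k$, that is, $V_1+V_2\ge\frac12$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:sys2}}
\begin{proof}
There are at most $(k+1)m$ pairs $\ell$, $-\ell-5$, and each pair sums to $-5$. This gives (a).

For (b), we check that each $\ell$ lies in $[-5,0]$ at the intended point. The function indexed by $(j,u_{j-1})$ vanishes. For $u\ne u_{j-1}$, both $\chi$ terms have magnitude at most $\delta$ by \eqref{eq:intended}. The value is then at most $1+\delta-\lambda(1-\delta)=4\delta^2-2\delta\le0$, and at least $-\lambda(1+\delta)\ge-5$. Finally $\chi_{k,u}-\frac12\in[-1,0]$ for $u\in U$.

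For (c), let $u_k\in U$ and fix any point. Put $y_j=1-\chi_{j,u_j}$, so that $y_0=0$. Let $V_j=(y_j-\lambda y_{j-1})_+$ for $j\in[k]$, and let $V_{k+1}=(\frac12-y_k)_+$. These are the positive parts of distinct functions of the system. Since $y_j\le\lambda y_{j-1}+V_j$, we obtain
\[
\tfrac12\le y_k+V_{k+1}\le\lambda^k\sum_{j=1}^{k+1}V_j\le e^{4\delta k}\sum_{j=1}^{k+1}V_j.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}\label{app:lower}
\begin{proof}
Let $k=2T+3\le5T$. Unused columns of $A$ are set to zero.

(i) Let $Q$ be the largest even integer smaller than $1/(8\tau\eps)$. Since $\tau\eps\le1/32$, we have $Q\ge1/(16\tau\eps)\ge2$. With $\delta=1/(4k)$, each bucket takes $k(\kappa+1)=O(k^3L)$ variables. If $c$ is small enough, the assumption on $T$ allows $B=\Omega(d/(k^3L))$ buckets, with $B\ge1$. The system of Lemma~\ref{lem:sys1} has $\tau\eps\Lambda\le2\tau\eps Q<\frac14=\Gamma/2$. Lemma~\ref{lem:reduction} gives
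\[
s\ge\frac{BQ}{36k^3}=\Omega\Big(\frac d{\tau\eps\,T^6L}\Big).
\]
Multiplying all rows by $4k$ makes the entries integers of magnitude $O(k)=O(d)$.

(ii) Suppose $T$ is smaller than the claimed bound. Then $k=O(d)$. Take $m=Q=36k^3s+2$ and $1/\delta=\lceil\max\{2,8k/L\}\rceil$. The system of Lemma~\ref{lem:sys2} has
\[
k\kappa=O\big(k(1+k^2/L^2)\ln(sd)\big)
\]
variables, which is at most $d$ if $c$ is small enough. Its gap satisfies $\Gamma\ge\frac12e^{-L/2}$. We have $20(k+1)m\le(sd)^{O(1)}$, so the assumption $\ln(sd)\le cL$ gives $20(k+1)m<e^{L/2}$ for small $c$. Hence
\[
\tau\eps\Lambda\le5(k+1)me^{-L}<\tfrac14e^{-L/2}\le\Gamma/2 .
\]
Lemma~\ref{lem:reduction} now gives $s\ge m/(36k^3)>s$, a contradiction. Multiplying all rows by $2/\delta$ makes the entries integers of magnitude $O(d)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:sample}}
\begin{proof}
Since $\psi$ is convex and $|\psi'|\le1$, Lemma~\ref{lem:lewis} gives
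\[
0\le D_i(x,y)\le2|\langle A_i,x-y\rangle|\le2w_i\|A(x-y)\|_1 .
\]
Thus pairs with $Ax=Ay$ and rows with $w_i=0$ can be ignored. The functions $f_{x,y}(i)=D_i(x,y)/(2w_i\|A(x-y)\|_1)$ take values in $[0,1]$. Treat $\|A(x-y)\|_1$ as one more free parameter. As $\psi$ has three pieces, each of degree at most two, the class has pseudo-dimension $O(d)$.

Under the sampling distribution, $D(x,y)=2W\|A(x-y)\|_1\E f_{x,y}$. The same formula with $\widehat\E$ gives $\frac45\wt D(x,y)$. Apply Lemma~\ref{lem:lls} with $\nu=\Theta(\eps'\tau/d)$, small enough that $W\nu/5\le\frac45\eps'\tau$. With probability at least $0.9$,
\[
\big|\tfrac45\wt D(x,y)-D(x,y)\big|\le\tfrac15D(x,y)+\tfrac45\eps'\tau\|A(x-y)\|_1\qquad\text{for all }x,y.
\]
Finally, $\tau\|A(x-y)\|_1\le\tau\|Ax-b\|_1+\tau\|Ay-b\|_1\le F(x)+F(y)$.
\end{proof}

\subsection{Proofs of Lemma~\ref{lem:contract} and Theorem~\ref{thm:upper}}\label{app:upper}
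\begin{proof}[Proof of Lemma~\ref{lem:contract}]
Write $F^*=F(x^*)$, $\Delta_t=F(x_t)-F^*$ and $\wt D_t=\wt D(x^*,x_t)$. Since $F^*\ge\tau\zeta$, the choice of $\mu$ gives $F-\eps'F^*\le G\le F$. Up to an additive constant, the function minimized in step $t$ is
\[
\Phi(x)=G(x)+\wt D(x,x_t)-D(x,x_t).
\]
By \eqref{eq:sandwich}, $\Phi(x)\ge G(x)-\mathcal E(x,x_t)$, which is at least $(1-\eps')F(x)$ minus a constant. As $\Phi$ depends only on $Ax$, it has a minimizer. The Bregman divergence of $\Phi$ is $\wt D$, and $\nabla\Phi(x_{t+1})=0$. Therefore
\[
\Phi(x_{t+1})+\wt D_{t+1}=\Phi(x^*).
\]
The upper bound in \eqref{eq:sandwich} gives $\wt D-D\le\frac13\wt D+\mathcal E$. Hence
\[
G(x_{t+1})-\mathcal E(x_{t+1},x_t)+\wt D_{t+1}\le G(x^*)+\tfrac13\wt D_t+\mathcal E(x^*,x_t).
\]
Substituting the bounds on $G$ and the definition of $\mathcal E$,
\[
\Delta_{t+1}+\wt D_{t+1}\le\tfrac13\wt D_t+\eps'(\Delta_{t+1}+2\Delta_t+5F^*).
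\]
All of $\Delta_t$, $\Delta_{t+1}$, $\wt D_t$, $\wt D_{t+1}$ are nonnegative, and $\eps'\le1/20$. So $\frac{19}{20}\Psi_{t+1}\le\frac13\Psi_t+5\eps'F^*$, which implies the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Step 1 takes one pass, since $x_0$ and $\zeta$ are determined by the Gram matrix of $[A\ b]$. We have $F(x_0)\le\sqrt n\,\zeta\le\sqrt n\,F^*/\tau$ and $D(x^*,x_0)\le2(F^*+F(x_0))/\tau$. So \eqref{eq:sandwich} gives $\Psi_0=O(\sqrt n/\tau^2)F^*$. By Lemma~\ref{lem:contract},
\[
F(x_t)-F^*\le\Psi_t\le2^{-t}\Psi_0+0.6\,\eps F^*,
\]
which is at most $\eps F^*$ after $O(\log\frac{2n}{\tau\eps})$ steps.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cheb}}
\begin{proof}
(i) Take $k=2T+3$, $B=1$, $m=Q=36k^3s+2$ and $\delta=1/(4\alpha(k+1))$. Use the functions $R_{j,u}$ as rows. There are $O(sT^4)$ rows with entries in $\{-1,0,1\}$, in $k\kappa=O(\alpha^2T^3\ln(sT))$ variables. If the claimed inequality fails, then $k\kappa\le d$.

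By Lemma~\ref{lem:chain}, if $u_k\notin U$, then the optimum is at most $2\delta$. An $\alpha$-approximate solution then has all residuals of magnitude at most $1/(2(k+1))$. If $u_k\in U$, then every point has a residual of magnitude at least $1/(k+1)$. As in Lemma~\ref{lem:reduction}, the players decide between these cases with $k-1$ messages. This contradicts Lemma~\ref{lem:pointer}.

(ii) Let $\mathrm{OPT}$ be the optimum and $N=|S|=O(d\log n)$. Lemma~\ref{lem:wy} gives
\[
\|Ax-b\|_\infty\le H(x)\le\sqrt N\,\|Ax-b\|_\infty,\qquad \|Ay\|_\infty\le\|A_Sy\|_2 .
\]
So a minimizer of $H$ is a $\sqrt N$-approximation, which settles the cases $T\le3$ and $\theta_0=0$. Otherwise, one of the values $\theta$ lies in $[\mathrm{OPT},2\,\mathrm{OPT}]$. Fix it. An optimal point violates no row, so $\theta$ is never discarded, and $H(x_t)^2\le N\theta^2$ for all $t$.

Apply Lemma~\ref{lem:lls} in each round to the indicators of the sets of rows violated by the points of $\RR^d$. With probability at least $0.9$, for all $t\le J$, the rows violated by $x_t$ carry at most a $1/J$ fraction of the current weight. The total weight after $J$ rounds is then at most $n(1+1/J)^J\le en$. Hence each row is violated by at most $\log_2(en)$ of $x_1,\dots,x_J$.

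Let $e_t=(\|Ax_t-b\|_\infty-\theta)_+$. The worst row of $x_t$ is not violated by $x_{t+1}$, so $\|A_S(x_{t+1}-x_t)\|_2\ge e_t$. Also, $x_t$ minimizes the quadratic $H^2$ over a convex set that contains $x_{t+1}$. Therefore
\[
H(x_{t+1})^2\ge H(x_t)^2+\|A_S(x_{t+1}-x_t)\|_2^2\ge H(x_t)^2+e_t^2,
\]
and $\sum_{t\le J}e_t^2\le N\theta^2$. Each of the averaged iterates thus has $e_t\le\theta\sqrt{2N/J}$. Combining the two bounds row by row,
\[
\|Ax_\theta-b\|_\infty\le\theta\Big(1+\frac{2\log_2(en)}J\sqrt{\frac{2N}J}\Big)=O\Big(1+\sqrt{d\log^3n/T^3}\Big)\mathrm{OPT}.
\]
The algorithm makes $J+3=T$ passes and stores $\poly(d\log n)$ rows. Each iterate solves a convex quadratic program with rational data, so it can be chosen with $\poly(d\log n)$ bits. The weight of a row is recomputed from the stored iterates.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:gadget}}
\begin{proof}
Let $Z$ be the set of integers $t=\sum_{j=1}^qM^{q-j}t_j$ whose digits $t_j$ are keys. Fix a key $u$, and write $t_0=u$. For a player $P\in\{A,B\}$ and $t\in Z$, define
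\[
g^P(t)=\sum_{j:\ P\text{ holds }h_j}M^{q-j}h_j(t_{j-1}),\qquad \phi^P(t)=4t-8g^P(t).
\]
The digits of $t^*=t^*(u)$ satisfy $t_j=h_j(t_{j-1})$. So $g^A(t^*)+g^B(t^*)=t^*$, and $\phi^A(t^*)+\phi^B(t^*)=0$.

Suppose $t<t'$ in $Z$ first differ in digit $j$. Only the terms of $g^P$ with index greater than $j$ can differ, and $(m-1)\sum_{i>j}M^{q-i}\le M^{q-j}/8$. Hence $|g^P(t')-g^P(t)|\le M^{q-j}/8$, while $t'-t\ge\frac78M^{q-j}$. It follows that $\phi^P(t')-\phi^P(t)\ge2(t'-t)\ge2$.

Let $f_u^P$ be the continuous piecewise linear function with $f_u^P(0)=0$ and the following slopes. On $(-\infty,0)$ its slope is $\phi^P(0)-1$. From each $t\in Z$ to the next element of $Z$, or to $+\infty$, its slope is $\phi^P(t)+1$. By the previous paragraph $f_u^P$ is convex, and its subdifferential at $t\in Z$ contains $[\phi^P(t)-1,\phi^P(t)+1]$. Consequently
\begin{equation}\label{eq:sharp}
(f_u^A+f_u^B)(t)\ge(f_u^A+f_u^B)(t^*)+2|t-t^*|\qquad\text{for all }t\in\RR.
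\end{equation}
The function $f_u^P$ has $m^q+1$ pieces, with integer breakpoints and integer slopes of magnitude at most $9M^r$. In particular $|f_u^P|\le K/2$ on $[0,M^r]$. Now define
\[
F^P(z,t)=\max_u\big\{f_u^P(t)+K(2uz-u^2)\big\},
\]
where $u$ ranges over the keys. Properties (i) and (ii) are immediate. Since $2uz-u^2=z^2-(u-z)^2$, every key $z$ satisfies $F^P(z,t)\ge f_z^P(t)+Kz^2$, with equality for $t\in[0,M^r]$. As $t^*(z)$ lies in this interval, (iii) follows from \eqref{eq:sharp}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lp}}\label{app:lp}
\begin{proof}
Let $D=\lfloor d/7\rfloor$, $r=\lfloor\log n/(C\log s)\rfloor\ge1$, $k=Dr$ and $m=36k^3s+2$. Since $k\le d\log_2n\le s$, we have $m\le38s^4$.

For each block $i\in[D]$ introduce variables $t_i$ and $t_i'$. Put $z_0=u_0$ and $z_i=t_i-Mt_i'$. Apply Lemma~\ref{lem:gadget} to the permutations $\pi_{(i-1)r+1},\dots,\pi_{ir}$, obtaining $F_i^A$ and $F_i^B$. Apply it also to the first $r-1$ of them, obtaining $\bar F_i^A$ and $\bar F_i^B$. With $\gamma=8KmM$, define
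\[
\Phi_i=(F_i^A+F_i^B)(z_{i-1},t_i)+(\bar F_i^A+\bar F_i^B)(z_{i-1},t_i'),\qquad \Phi=\sum_{i=1}^D\gamma^{D-i}\Phi_i .
\]
Let $x^\circ$ be the point at which $t_i$ and $t_i'$ equal the two values $t^*(u_{(i-1)r})$ given by the lemma. At this point $z_i=u_{ir}$ for every $i$.

We claim that $x^\circ$ is the unique minimizer of $\Phi$. For any point $x$, let $e_i$ be the $\ell_1$ distance between $(t_i,t_i')$ and its value at $x^\circ$, and let $e_0=0$. Then $|z_i-u_{ir}|\le Me_i$. By Lemma~\ref{lem:gadget}(ii), replacing $z_{i-1}$ by $u_{(i-1)r}$ changes $\Phi_i$ by at most $4\cdot2Km\cdot Me_{i-1}=\gamma e_{i-1}$. So Lemma~\ref{lem:gadget}(iii) gives $\Phi_i(x)-\Phi_i(x^\circ)\ge2e_i-\gamma e_{i-1}$. Summing,
\[
\Phi(x)-\Phi(x^\circ)\ge\sum_{i=1}^D\gamma^{D-i}(2e_i-\gamma e_{i-1})\ge\sum_{i=1}^D\gamma^{D-i}e_i,
\]
which proves the claim.

To obtain a linear program, introduce one variable for each of the four functions in $\Phi_i$, and constrain it to be at least every affine piece of that function. These constraints are known to the owner of the function. Introduce also a variable $Y_i$, constrained to be at least $\gamma Y_{i-1}$ plus the sum of these four variables, where $Y_0=0$. The objective is to minimize $Y_D$. For given $t_i$ and $t_i'$, the least feasible value of $Y_D$ is $\Phi$. Hence every optimal solution has $z_D=u_k$.

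The program has $7D\le d$ variables and at most $9Dm^{r+1}$ constraints, each involving at most six variables. Its coefficients are integers of magnitude $M^{O(r)}$. Both quantities are $s^{O(r)}$, so they are at most $n$ when $C$ is large enough. Repeating a constraint makes the number of constraints exactly $n$.

A $T$-pass algorithm yields a protocol with $2T$ messages, in the last of which Alice reports whether $z_D\in U$. Since $s<m/(36k^3)$, Lemma~\ref{lem:pointer} forces $2T\ge k$. Thus $T\ge Dr/2=\Omega(d\log n/\log s)$.
\end{proof}

\end{document}
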